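\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sine}{\mathrm{Sine}}
\begin{document}
\title{On the universality of the $\Sine_\beta$ operator and of its flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Najnudel and Nikeghbali asked for a random operator which has the sine process as its spectrum and which is a limit of the classical matrix ensembles. Valk\'o and Vir\'ag constructed the $\Sine_\beta$ operator and obtained it from exactly solvable ensembles. We prove that this operator is universal. For every real or complex Wigner matrix with finite moments, and at every fixed bulk energy, the tridiagonal matrix produced by the Lanczos algorithm converges to it. The continued fraction of the matrix converges to a hyperbolic Brownian motion, and the eigenvectors, the resolvent and the unitary flow converge to those of the operator driven by this motion. More generally, we show that any bounded ensemble with $\Sine_\beta$ statistics converges to the $\Sine_\beta$ operator at a typical energy, when the algorithm is started from a random vector. The number of Lanczos steps is converted into the time of the operator by a deterministic function, given by a constrained equilibrium problem.
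\end{abstract}
\maketitle

\section{Introduction}

In the bulk of the spectrum, and at the scale of their spacing, the eigenvalues of a large random matrix form a point process which usually depends on the model only through a parameter $\beta$. This is the $\Sine_\beta$ process, determinantal with sine kernel when $\beta=2$. One may ask whether the matrix itself, and not only its spectrum, has a universal limit. This question is the starting point of Najnudel and Nikeghbali in \cite{NN}. They call for an infinite-dimensional operator whose spectrum is the sine process, together with a proof that the classical ensembles converge to it. They carry out this program for virtual permutations, whose large powers converge to a flow of operators.

For the Haar measure on the unitary group, a limit flow was then constructed by Maples, Najnudel and Nikeghbali \cite{MNN}. Valk\'o and Vir\'ag, who had found the Brownian carousel in the tridiagonal model of the Gaussian ensembles \cite{VV09}, defined in \cite{VV17} the $\Sine_\beta$ operator. It is a Dirac operator whose coefficients are given by a hyperbolic Brownian motion. They proved in \cite{VV20} that it is the limit of the circular $\beta$-ensemble; see \cite{LV,PP} for related limits. These results use an exact symmetry, or explicit independent recursion coefficients. At the edge of the spectrum more is known: the stochastic Airy operator of \cite{RRV} was shown to be universal for $\beta$-ensembles by Krishnapur, Rider and Vir\'ag \cite{KRV} (see \cite{Kw} for recent work at the edge). In the bulk, the universality of the eigenvalues is established for Wigner matrices \cite{BEYY} and for many other models, but to our knowledge no corresponding result was known for the operator. The tridiagonal form of a Wigner matrix has no explicit law. Its first entries are understood by the methods of \cite{PT}, whereas the bulk operator involves a positive proportion of the rows. These rows have been studied in physics, see \cite{BMW}.

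In this article we prove the universality of the operator. Let $H$ be a real ($\beta=1$) or complex ($\beta=2$) Wigner matrix of size $N$, normalized so that its spectrum fills $[-2,2]$. The Lanczos algorithm, started from the first basis vector, turns $H$ into a tridiagonal matrix with diagonal entries $a_k$ and off-diagonal entries $b_k$. Fix $E\in(-2,2)$, put $t_*=1-E^2/4$, and for $k<t_*N$ let
\begin{equation}\label{cf}
Z_k=\cfrac{1}{a_1-E-\cfrac{b_1^2}{a_2-E-\cdots-\cfrac{b_{k-1}^2}{a_k-E-b_k^2\,\omega_k}}},
\end{equation}
where $\omega_k$ is the root of $(1-k/N)\omega^2+E\omega+1=0$ in the upper half-plane. We show (Theorem \ref{wigner}) that the path $t\mapsto Z_{\lfloor tN\rfloor}$ converges in law, in the topology of convergence in measure on $[0,t_*)$, to a hyperbolic Brownian motion observed at time $-\frac2\beta\log(1-t/t_*)$. The rescaled matrix $N\sqrt{4-E^2}\,(H-E)$ converges to the $\Sine_\beta$ operator driven by this motion. The convergence holds for the eigenvectors written in the Lanczos basis, in the norm resolvent sense, and for the flow obtained from the powers of order $N$ of $e^{i(H-E)}$ (Corollary \ref{final}).

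We also prove a result which needs no structure of the matrix (Theorem \ref{general}). If an ensemble has $\Sine_\beta$ statistics and a limiting density $\rho$, and the starting vector is random, then at a typical energy $E$ the first $tN$ rows of its tridiagonal form converge to the part $[0,\rho_t(E)/\rho(E)]$ of the $\Sine_\beta$ operator. Here $\rho_t$ has minimal logarithmic energy among the densities of mass $t$ lying below $\rho$. This applies to $\beta$-ensembles and to random regular graphs of fixed degree. In both theorems the universality of the eigenvalues is an input, and we do not give a new proof of it.

The proofs start from a theorem of de Branges, which says that a canonical system depends continuously on its Weyl function. It was used for local limits of orthogonal polynomials by Eichinger, Luki\'c and Simanek \cite{ELS}. It gives convergence only after an unknown random reparametrization, and does not say which rows of the matrix produce which part of the operator. Our main work is to identify this clock. A positive harmonic function, of the kind used in the Szeg\H{o} theory of canonical systems \cite{BD}, shows that the microscopic clock is never behind a macroscopic one. At a typical energy, a count of zeros forces equality, in the manner of \cite{Sim}. At a fixed energy we use instead interpolation with a multiplier, a classical device of Levinson and of Beurling and Malliavin. Once the clock is known, strict convexity gives the convergence of the path. The measure $\rho_t$ is that of Rakhmanov \cite{Rak}, and its role for the Lanczos algorithm at the macroscopic scale was found by Kuijlaars \cite{Kui}.

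Section \ref{s2} puts tridiagonal matrices and the $\Sine_\beta$ operator in a common framework. Section \ref{s3} identifies the clock for general ensembles, and Section \ref{s4} treats Wigner matrices at a fixed energy. In Section \ref{s5} we deduce the convergence of the flows.

\section{Jacobi matrices and the $\Sine_\beta$ operator as canonical systems}\label{s2}

Let $\C_+$ be the upper half-plane, $d$ its hyperbolic distance, and $\J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. For $2\times2$ matrices, $\|\cdot\|$ is the Hilbert--Schmidt norm. A \emph{Hamiltonian} is a locally integrable function $R$ from an interval $[0,L)$ to the real nonnegative $2\times 2$ matrices. We put $A(s)=\int_0^sR$, and we let $M(s,z)$ solve the canonical system
$$\J\,\partial_sM=zR(s)M,\qquad M(0,z)=I.$$
The first column of $M$ is denoted by $Y$. Suppose that $\tr A(s)\to\infty$ as $s\to L$. Except in one trivial case, there is for each $z\in\C_+$ a unique number $m(z)$ such that $\psi=M(\cdot,z)(-m(z),1)^T$ satisfies $\int\psi^*R\psi<\infty$. The integral is then $\Im m(z)/\Im z$. The Herglotz function $m$ is the \emph{Weyl function}. It is invariant under changes of time, and the parameter $\ell=\tr A(s)$ is called the \emph{trace time}. We use the following classical results of de Branges and Krein (see \cite{dB,Rem}).

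\begin{proposition}\label{classical}
\begin{enumerate}
\item[(i)] For Hamiltonians parametrized by trace time, $m_N\to m$ locally uniformly if and only if $A_N\to A$ locally uniformly. In this case $M_N\to M$ locally uniformly in $(\ell,z)$.
\item[(ii)] Suppose that $R$ is positive definite on $[0,s]$, and let $\tau=\int_0^s\sqrt{\det R}$. Then $y^{-1}\log\|M(s,iy)\|\to\tau$ as $y\to\infty$. For real unit vectors $c$, the function $c\cdot Y(s,\cdot)$ has only real zeros, and their number in $[-X,X]$ is $2\tau X/\pi+o(X)$, uniformly in $c$.
\end{enumerate}
\end{proposition}

We now describe the limit object. For $Z\in\C_+$, let
$$R(Z)=\frac1{2\Im Z}\begin{pmatrix}1&\Re Z\\ \Re Z&|Z|^2\end{pmatrix}.$$
Then $\det R(Z)=1/4$. If $g\in SL_2(\R)$ maps $(-Z,1)^T$ to a multiple of $(-Z',1)^T$, one has
\begin{equation}\label{cov}
g^TR(Z')g=R(Z),\qquad\text{and always}\qquad \tr\big(R(Z')^{-1}R(Z)\big)=2\cosh d(Z,Z').
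\end{equation}
Let $\mathcal B$ be a hyperbolic Brownian motion started from $w\in\C_+$. It solves $d\mathcal B=\Im\mathcal B\,(dW_1+i\,dW_2)$, with $W_1,W_2$ independent standard Brownian motions. For $\beta>0$, put
$$B_s=\mathcal B\Big(-\frac4\beta\log(1-s)\Big),\qquad 0\le s<1,$$
and let $B_1\in\R$ be the limit of this path. The \emph{$\Sine_\beta$ operator} is $\mathcal Tf=R(B_s)^{-1}\J f'$. It acts in the space $\mathcal H$ of functions $f:[0,1)\to\C^2$ with norm $\|f\|^2=\int_0^1f^*R(B_s)f\,ds$. The boundary conditions are that $f(0)$ is parallel to $(1,0)^T$ and, when $\tr R(B_s)$ is integrable, that $f(1)$ is parallel to $(-B_1,1)^T$. In the latter case we extend the Hamiltonian to $[1,\infty)$ by the orthogonal projection with kernel spanned by $(-B_1,1)^T$. From now on, $A,M,Y$ without index refer to this Hamiltonian, and $m_B$ is its Weyl function.

\begin{proposition}[Valk\'o and Vir\'ag \cite{VV17,VV23}]\label{VV}
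Almost surely, $\mathcal T$ is self-adjoint with simple discrete spectrum $(x_j)$. This spectrum is the $\Sine_\beta$ process, of density $1/2\pi$. Define $\gamma_j$ by $\|Y(\cdot,x_j)\|^{-2}=2\gamma_j\Im w$. Then the $\gamma_j$ are independent gamma variables of shape $\beta/2$ and mean $1$, independent of the spectrum.
\end{proposition}

These references take $w=i$ and use the reflected path $-\overline B$, which has the same law. The general case follows by an affine map, because \eqref{cov} gives $m_{gB}=g\,m_B$ for every M\"obius isometry $g$. We write $\Xi=\sum_j\delta_{(x_j,\gamma_j)}$. The measure in the Herglotz representation of $m_B$ is $2\Im w\sum_j\gamma_j\delta_{x_j}$. Moreover
\begin{equation}\label{infty}
m_B(iy)\to w\qquad(y\to\infty).
\end{equation}
Indeed, $m_B(iy)$ is the value at $i$ of the Weyl function of $R(B_{s/y})$. This Hamiltonian tends to the constant $R(w)$, whose Weyl function is $w$.

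Let us turn to matrices. Let $H$ be Hermitian of size $N$, let $v$ be a unit vector, and let $\mu$ be the spectral measure of $(H,v)$, with $n\le N$ atoms. The Gram--Schmidt procedure applied to $v,Hv,H^2v,\dots$ gives the Lanczos vectors $v_1=v,\dots,v_n$. In this basis $H$ is tridiagonal, with diagonal entries $a_1,\dots,a_n$ and off-diagonal entries $b_1,\dots,b_{n-1}\in(0,\|H\|]$. Set $b_0=b_n=1$. Let $p_k(\lambda)$ and $\hat p_k(\lambda)$ be the solutions of
\begin{equation}\label{rec}
b_ku_{k+1}+a_ku_k+b_{k-1}u_{k-1}=\lambda u_k
\end{equation}
with $(p_1,p_0)=(1,0)$ and $(\hat p_1,\hat p_0)=(0,1)$. Then $v_k=p_k(H)v$. The polynomial $p_k$ has degree $k-1$ and leading coefficient $(b_1\cdots b_{k-1})^{-1}$, and $p_1,\dots,p_n$ are orthonormal for $\mu$. The zeros of $p_{n+1}$ are the atoms of $\mu$. We recall that for $j<k\le n+1$, a zero of $p_k$ lies between any two zeros of $p_j$. The Christoffel--Darboux identity $\Im\lambda\sum_{j<k}|p_j|^2=b_{k-1}\Im(p_k\overline{p_{k-1}})$ gives
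\begin{equation}\label{CD}
1\le\sum_{j<k}|p_j(\lambda)|^2\le\frac{\|H\|^2\,|p_k(\lambda)|^2}{(\Im\lambda)^2}\qquad(2\le k\le n).
\end{equation}
The transfer matrix
$$T_k(\lambda)=\begin{pmatrix}p_{k+1}&\hat p_{k+1}\\ b_kp_k&b_k\hat p_k\end{pmatrix}=\frac1{b_k}\begin{pmatrix}\lambda-a_k&-1\\ b_k^2&0\end{pmatrix}T_{k-1}(\lambda)$$
has determinant one. For $\Im\lambda\ge0$, its M\"obius action maps $\C_+$ into itself.

Fix an energy $E$ and a point $w\in\C_+$, and put $D=2N\Im w$. In the applications, $w$ is the Stieltjes transform of the limiting density $\rho$ at $E$, so that $D=2\pi N\rho(E)$. With $(\lambda_j,u_j)$ the eigenvalues and an orthonormal eigenbasis of $H$, define
$$\Xi_N=\sum_j\delta_{(D(\lambda_j-E),\,N|\langle v,u_j\rangle|^2)},\qquad F_N(z)=\langle v,(H-E-z/D)^{-1}v\rangle,$$
$$\xi_k=(p_k(E),\hat p_k(E))^T,\qquad A_N(k)=\frac1D\sum_{j\le k}\xi_j\xi_j^T.$$
Convergence of $\Xi_N$ is tested on bounded continuous functions on $\R\times[0,\infty)$ which vanish when the first coordinate is large in absolute value. The following is the standard way of writing a Jacobi matrix as a canonical system.

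\begin{proposition}\label{jacobi}
Consider the Hamiltonian equal to $\xi_k\xi_k^T/D$ on $[k-1,k)$ for $k\le n$, and to $\xi_{n+1}\xi_{n+1}^T/D$ on $[n,\infty)$. Its Weyl function is $F_N$, and its solution $M_N$ satisfies
$$T_k(E+z/D)=T_k(E)M_N(k,z),\qquad p_k(E+z/D)=\xi_k\cdot Y_N(s,z)\quad(k-1\le s\le k).$$
\end{proposition}
\begin{proof}
Put $\zeta=z/D$ and $P_k=T_k(E)^{-1}T_k(E+\zeta)$. The recursion for $T_k$ gives
$$P_kP_{k-1}^{-1}=I+\frac{\zeta}{b_k}T_k(E)^{-1}e_1e_1^TT_{k-1}(E)=I-\zeta\J\xi_k\xi_k^T=\exp(-\zeta\J\xi_k\xi_k^T).$$
Hence $P_k=M_N(k,z)$. The formula for $p_k$ holds at $s=k-1$, and $\xi_k\cdot Y_N$ is constant on $[k-1,k]$. Finally, the coordinates of $(H-E-\zeta)^{-1}v$ solve \eqref{rec} with $(u_1,u_0)=(F_N(z),-1)$ and $u_{n+1}=0$. The last equality is the condition of square integrability on $[n,\infty)$.
\end{proof}

For random matrices, we shall check the convergence of $F_N$ by the next criterion.

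\begin{proposition}\label{criterion}
Let $(H,v)$ be random, and let $(E,w)$ have a law which does not depend on $N$. Suppose that $(E,w,\Xi_N)\to(E,w,\Xi)$ in law, with $\Xi$ independent of $(E,w)$. Suppose also that $\langle v,(H-E-iy/N)^{-1}v\rangle-w\to0$ in probability, when $N\to\infty$ and then $y\to\infty$. Then $(E,w,\Xi_N,F_N)\to(E,w,\Xi,m_B)$ in law, where $B$ starts from $w$.
\end{proposition}
\begin{proof}
The second assumption makes the Herglotz functions $F_N$ tight. In a joint subsequential limit, the limit $F$ has the measure determined by $\Xi$, so it differs from $m_B$ by an affine function. Both functions tend to $w$ in probability along the imaginary axis, by assumption and by \eqref{infty}. Hence they are equal.
\end{proof}

Skorokhod's representation theorem will reduce us to the following deterministic situation.

\begin{definition}
Fix a path $B$ started from $w$. A sequence $(H_N,v,E_N,w_N)$ is \emph{convergent} if $\limsup\|H_N\|<\infty$, $E_N\to E$, $w_N\to w$, and $F_N\to m_B$ locally uniformly. Its \emph{clock} is
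$$S_N(k)=\sup\{s\in[0,1):\ \tr A(s)\le\tr A_N(k)\}.$$
\end{definition}

By Proposition \ref{classical}(i), if $S_N(k_N)\to s<1$, then
\begin{equation}\label{soft}
A_N(k_N)\to A(s),\qquad M_N(k_N,z)\to M(s,z)\quad\text{locally uniformly in }z.
\end{equation}
It remains to find how $S_N(k)$ depends on $k/N$.

\section{A deterministic clock for general ensembles}\label{s3}

We compare the clock with the polynomial $p_k$ at two scales: with its zeros at distance $1/N$ from $E$, and with its growth at distance of order one.

\begin{proposition}\label{two}
Consider a convergent sequence, and indices $2\le k=k_N\le n$ such that $S_N(k)\to S$.
\begin{enumerate}
\item[(i)] If $\mathcal N_N(X)$ is the number of zeros of $p_k$ within distance $X/N$ of $E_N$, then
$$\liminf_{X\to\infty}\liminf_{N\to\infty}\frac{\mathcal N_N(X)}{2X}\ge\frac{S\Im w}\pi.$$
\item[(ii)] If $S<1$, then for all $\eta>0$,
$$\limsup_{N\to\infty}\frac1N\log|p_k(E_N+i\eta)|\le S\eta\Im w.$$
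\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $0<s<S$. For large $N$, the trace time $\tr A(s)$ is reached in an interval $[j-1,j]$ with $j\le k$. By Propositions \ref{jacobi} and \ref{classical}(i), the limit points of $p_j(E_N+z/D)/|\xi_j|$ are functions $c\cdot Y(s,z)$ with $|c|=1$. Their zeros have density $s/2\pi$, by Proposition \ref{classical}(ii). By Hurwitz's theorem, and since $p_j$ has real zeros, we obtain the bound for $p_j$ with $s$ in place of $S$. In any interval, $p_k$ has at least as many zeros as $p_j$, minus one. Let $s$ increase to $S$.

(ii) Write $P(z)=M_N(k-1,z)$, and consider the polynomial
$$\mathfrak a(z)=\tfrac12\,(1,i)\,P(z)\,(1,-i)^T.$$
For $\Im z\ge0$, the ratio of the two coordinates of $P(z)(1,-i)^T$ lies in $\C_+$. Hence $\mathfrak a$ has no zero in the closed upper half-plane. For real $z$, we have $4|\mathfrak a|^2=\|P\|^2+2\ge4$. The rational functions $1/\mathfrak a$ and $P_{ij}/\mathfrak a$ are therefore bounded on $\R$ by $1$ and $2$, and the same bounds hold in $\C_+$ by the maximum principle. Thus $\log|\mathfrak a|$ is a nonnegative harmonic function in $\C_+$, and $|\mathfrak a|\le\|P\|\le4|\mathfrak a|$ there. By the Poisson representation, $y^{-1}\log|\mathfrak a(iy)|$ is nonincreasing. So, for $0<y\le D\eta$,
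$$\frac{\log\|P(iD\eta)\|-\log4}{D\eta}\le\frac{\log\|P(iy)\|}{y}.$$
We may assume that $S_N(k-1)\to S'\le S$. When $N\to\infty$ and then $y\to\infty$, the right-hand side tends to $S'/2$, by \eqref{soft} and Proposition \ref{classical}(ii). Since $S<1$, the trace of $A_N(k)$ is bounded, and so $\|T_{k-1}(E_N)\|=O(\sqrt N)$. We conclude from $|p_k(E_N+i\eta)|\le\|T_{k-1}(E_N)\|\,\|P(iD\eta)\|$.
\end{proof}

Let $\rho$ be a compactly supported probability density which belongs to $L^q$ for some $q>1$. Let $w(E)$ be the boundary value of $\int\rho(x)(x-z)^{-1}dx$, so that $\Im w(E)=\pi\rho(E)$ almost everywhere. For a density $0\le\sigma\le\rho$, the potential $U_\sigma(z)=\int\log|z-x|\,\sigma(x)\,dx$ is continuous on $\C$. For $0<t<1$, let $\rho_t$ minimize the energy $-\int U_\sigma\,\sigma$ among these densities of mass $t$, and put
$$\varphi_t=U_{\rho_t}-\min_\R U_{\rho_t},\qquad s_E(t)=\frac{\rho_t(E)}{\rho(E)}.$$
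We recall a sufficient condition for $\sigma$ of mass $t$ to be equal to $\rho_t$:
\begin{equation}\label{var}
U_\sigma=\min_\R U_\sigma\quad\text{almost everywhere on }\{\sigma<\rho\}.
\end{equation}
Indeed, if $\sigma+\nu$ is a competitor, then $\nu\le0$ on $\{\sigma=\rho\}$, so $\int U_\sigma\,\nu\le0$. The energy of $\sigma+\nu$ thus exceeds that of $\sigma$ by at least the energy of $\nu$, which is positive for $\nu\neq0$ of mass zero.

\begin{theorem}\label{general}
Let $(H_N,v)$ be random, with $\mathbb P(\|H_N\|\le C)\to1$ for some $C$. Let $E$ be independent of $(H_N,v)$, with density $\rho$, and take $w=w(E)$. Suppose that $(E,\Xi_N)\to(E,\Xi)$ in law, where $\Xi$ is independent of $E$.
\begin{enumerate}
\item[(a)] Let $0<t<1$ and $k=\lfloor tN\rfloor$. In probability, the counting measure of the zeros of $p_k$, divided by $N$, tends to $\rho_t$, and $N^{-1}\sum_{j<k}\log b_j\to\min_\R U_{\rho_t}$. Consequently $N^{-1}\log|p_k|\to\varphi_t$, locally uniformly on $\C\setminus\R$.
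\item[(b)] There is a coupling of copies $(H_N,v,E_N)$ of these triples with $E$ and with a path $B$ started from $w(E)$, such that the following holds almost surely. The sequence is convergent, $\Xi_N\to\Xi$, and for every rational $t\in(0,1)$ with $s_E(t)<1$,
$$A_N(\lfloor tN\rfloor)\longrightarrow\int_0^{s_E(t)}R(B_s)\,ds.$$
\end{enumerate}
\end{theorem}
\begin{proof}
Since the law of $E$ is fixed, we may adjoin countably many measurable functions of $E$ to any of the convergences in law below. We do so without further mention.

We first check the second assumption of Proposition \ref{criterion}. The function
$$g(x)=\pi^{-1}\Im\langle v,(H_N-x-iy/N)^{-1}v\rangle$$
is a probability density. The value $\pi g(E)$ is a Poisson integral of the weighted points of $\Xi_N$. By lower semicontinuity and \eqref{infty}, $\E(1-g(E)/\rho(E))_+\to0$ when $N\to\infty$ and then $y\to\infty$. This expectation is equal to $\frac12\E\|g-\rho\|_1$. By the weak $L^1$ inequality for the Hilbert transform, the real part of $\langle v,(H_N-E-iy/N)^{-1}v\rangle$ converges as well. Hence Proposition \ref{criterion} applies.

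Now replace $g(x)$ by the number of atoms of $\mu$ within distance $y/N$ of $x$, divided by $2y$. This function has integral $n/N\le1$, and the same argument shows that it tends to $\rho$ in $L^1$. So $n/N\to1$, and the counting measure of the atoms, divided by $N$, tends to $\rho$ in probability.

Fix $t$, let $k=\lfloor tN\rfloor$, let $\sigma_N$ be the counting measure of the zeros of $p_k$ divided by $N$, and let $c_N=-N^{-1}\sum_{j<k}\log b_j$. Take a subsequence along which $(E,\Xi_N,F_N,\sigma_N,c_N,\tr A_N(k))$ converges in law, the value $+\infty$ being allowed for the last two coordinates. Use Skorokhod's theorem. Almost surely the sequence is then convergent, $\sigma_N\to\sigma$, $c_N\to c\in(-\infty,\infty]$, and $S_N(k)\to S$. The pair $(\sigma,c)$ is independent of $E$. By interlacing, $\sigma\le\rho$, and $\sigma$ has mass $t$. Off the real axis,
$$N^{-1}\log|p_k|\to\varphi:=U_\sigma+c,$$
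and $\varphi\ge0$ by \eqref{CD}.

On the event $\{S<1\}$, Proposition \ref{two}(ii) gives $\varphi(E+i\eta)\le\pi\rho(E)S\eta$ for all $\eta>0$. Hence $c$ is finite and $\varphi(E)=0$. By independence, $E$ is almost surely a Lebesgue point of $\sigma$, so $\varphi(E+i\eta)/\eta\to\pi\sigma(E)$ as $\eta\to0$. We deduce
\begin{equation}\label{lower}
S\ge\sigma(E)/\rho(E),
\end{equation}
and this is also true when $S=1$. The right-hand side has expectation $t$. On the other hand, integration over the energy gives
$$\E\Big[\frac{\mathcal N_N(X)}{2X\rho(E_N)}\Big]\le\frac kN.$$
By Proposition \ref{two}(i) and Fatou's lemma, $\E S\le t$. Therefore \eqref{lower} is almost surely an equality.

In particular $S<1$, and hence $\varphi(E)=0$, almost surely on the event $\{\sigma(E)<\rho(E)\}$. By independence, almost surely, $\varphi$ vanishes almost everywhere on the set $\{\sigma<\rho\}$, which has positive measure. By \eqref{var}, $\sigma=\rho_t$ and $c=-\min U_{\rho_t}$. This proves (a), and shows that $S=s_E(t)$.

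By \eqref{soft}, the joint limit law of $E$, $\Xi_N$, $F_N$ and the matrices $A_N(\lfloor tN\rfloor)\mathbf 1_{s_E(t)<1}$, $t$ rational, does not depend on the subsequence. A last application of Skorokhod's theorem gives (b).
\end{proof}

\begin{remark}\label{examples}
Suppose that $v$ is independent of $H_N$ and uniform on the real or complex sphere, according as $\beta=1$ or $2$. Then the weights $|\langle v,u_j\rangle|^2$ are independent of the eigenvalues and have the Dirichlet law of parameter $\beta/2$. For general $\beta$ one can take $H_N$ diagonal and choose such weights, which gives the tridiagonal model of \cite{KRV}. In these cases the convergence assumption of Theorem \ref{general} concerns the eigenvalues only, and it follows from convergence to $\Sine_\beta$ at almost every fixed energy. So the theorem applies to the one-cut $\beta$-ensembles treated in \cite{LSY}. It also applies to random regular graphs of any fixed degree at least $3$, by \cite{OAI,HHW}.
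\end{remark}

\section{Wigner matrices at a fixed energy}\label{s4}

From now on in this section, $\rho$ is the semicircle density. We fix $E\in(-2,2)$ and take
$$w=\tfrac12\big(-E+i\sqrt{4-E^2}\big),\qquad D=N\sqrt{4-E^2},\qquad t_*=1-E^2/4.$$
For $0<r\le1$, put $\varrho_r(x)=\frac1{2\pi}\sqrt{(4r-x^2)_+}$ and
$$\Psi_r(\lambda)=U_{\varrho_r}(\lambda)-\tfrac14\Re\lambda^2-\tfrac12(r\log r-r).$$
The function $\Psi_r$ vanishes on $[-2\sqrt r,2\sqrt r]$. Its derivative is $-\frac12\sqrt{x^2-4r}$ for real $x>2\sqrt r$, and its vertical derivative in $\C_+$ is $\frac12\Re\sqrt{4r-\lambda^2}$. It follows from \eqref{var} that
\begin{equation}\label{semi}
\rho_t=\varrho_1-\varrho_{1-t},\qquad\varphi_t=\Psi_1-\Psi_{1-t},\qquad s(t):=s_E(t)=1-\sqrt{(1-t/t_*)_+}.
\end{equation}
For $0\le t<t_*$ and $\lambda=E+z/D$ close to $E$, we have
\begin{equation}\label{psi}
N\Psi_{1-t}(\lambda)=\Big(\frac{1-s(t)}2+O(|\lambda-E|)\Big)|\Im z|.
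\end{equation}

At a prescribed energy, Proposition \ref{two}(ii) still bounds the clock from below, but the count of zeros is no longer available. For the upper bound we use that $\mu$ has enough well separated atoms around $E$, at every scale. Fix $\delta_0>0$ such that $I_0=[E-\delta_0,E+\delta_0]\subset(-2,2)$, and put $\theta=19/20$.

\begin{definition}
The pair $(H,v)$ is \emph{$K$-regular} if there is a set $\Lambda$ of points $x=D(\lambda-E)$, with $\lambda\in I_0$, having the following properties.
\begin{itemize}
\item For each $x\in\Lambda$, the numbers $D\mu(\{\lambda\})$ and $\operatorname{dist}(x,\Lambda\setminus\{x\})$ are at least $K^{-1}(1+|x|)^{-1}$.
\item The signed measure $\Delta=\sum_{x\in\Lambda}\delta_x-\frac ND\,\rho(E+x/D)\mathbf 1_{|x|\le\delta_0D}\,dx$ gives to the interval between $0$ and $x$ a mass bounded in absolute value by $K(1+|x|)^\theta$, for all $x\in\R$.
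\end{itemize}
\end{definition}

\begin{proposition}\label{upper}
Consider a convergent sequence, with $E$ and $w$ as above, whose terms are $K$-regular for a fixed $K$. Let $0<t<t_*$ and $k=\lfloor tN\rfloor\le n$. If $N^{-1}\log|p_k|\to\varphi_t$ locally uniformly on $\C\setminus\R$, then $\limsup S_N(k-1)\le s(t)$.
\end{proposition}
\begin{proof}
We use the variable $z=D(\lambda-E)$, and constants may depend on $K$. In the disc $|z|\le\delta_0D/2$, define the analytic function
$$Q(z)=C_N\prod_{x\in\Lambda}(z-x)\,\exp\Big(N\int_{\R\setminus I_0}\log\Big(1-\frac{\lambda-E}{u-E}\Big)\rho(u)\,du-\frac{N\lambda^2}4\Big).$$
We choose $C_N>0$ so that $\log|Q(z)|=N\Psi_1(\lambda)+L(z)-L(i)$, where $L(z)=\int\log|z-x|\,d\Delta(x)$. Put $\mathcal E(z)=(1+|z|)^\theta\log(2+|z|)$. For $|\Im z|\ge1$, an integration by parts gives
\begin{equation}\label{Q}
\log|Q(z)|=N\Psi_1(\lambda)+O(\mathcal E(z)).
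\end{equation}
Indeed, the kernel $\Re\big(\frac1{x-z}-\frac1{x-i}\big)$ has integral $O(\log(2+|z|))$ in absolute value over $|x|\le2|z|+2$. It is $O((1+|z|)/x^2)$ elsewhere, and the boundary terms are $O(N^{\theta-1}(1+|z|))$.

For $|\Im z|\le1$, compare $Q(z)$ with $Q(\Re z+i)$. The modulus of the exponential factor changes by a bounded factor. A unit interval around $x$ contains $O((1+|x|)^\theta)$ points of $\Lambda$. Hence the points at distance more than $1$ from $\Re z$ change $\log|Q|$ by $O((1+|z|)^\theta)$. Treating the other points one by one, we obtain
\begin{equation}\label{Q'}
\log|Q'(x)|\ge-C\mathcal E(x)\quad(x\in\Lambda),\qquad \log|Q(z)|\ge N\Psi_1(\lambda)-o(N)\quad\text{if }\operatorname{dist}(z,\Lambda)\ge1/N.
\end{equation}

Choose $\kappa,\varepsilon>0$ with $\kappa+3\varepsilon<(1-s(t))/2$, and $\theta'\in(\theta,1)$. Let $g(z)=\prod_{j\ge1}\sin(c_jz)/(c_jz)$, where $c_j$ is proportional to $j^{-1/\theta'}$ and $\sum c_j=\varepsilon$. Then
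$$|g(z)|\le e^{\varepsilon|\Im z|},\qquad g(iy)\ge1,\qquad |g(x)|\le Ce^{-c|x|^{\theta'}}\quad(x,y\in\R).$$
Let $f(z)=D^{-1/2}\sum_{j<k}\alpha_jp_j(\lambda)$, with $\sum|\alpha_j|^2\le1$. By orthonormality, $|f(x)|^2\le K(1+|x|)$ for $x\in\Lambda$. Moreover $|f(z)|\le e^{N\varphi_t(\lambda)+o(N)}$, uniformly for bounded $\lambda$. This follows from \eqref{CD} away from the real axis. It extends to the axis because $|p_j(\lambda)|$ increases with $|\Im\lambda|$ and $\varphi_t$ is continuous. Consider
$$\Phi(z)=\frac{f(z)\,g(z)\,e^{-i\kappa z-z^2/D}}{Q(z)}$$
on the square $|\Re z|,|\Im z|\le\delta D$. We move its vertical sides by at most $1$, so that they are at distance at least $1/N$ from $\Lambda$. If $\delta$ is small, \eqref{semi}, \eqref{psi} and \eqref{Q'} give on the boundary
$$|\Phi(z)|\le\exp\big(o(N)-\varepsilon|\Im z|-(\Re z)^2/D\big)\le e^{-cN}.$$
For fixed $y\ge1$, the residue theorem now yields
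$$\Phi(iy)=\sum_{x}\frac{f(x)\,g(x)\,e^{-i\kappa x-x^2/D}}{Q'(x)\,(iy-x)}+O(e^{-cN}),$$
where $x$ runs over the points of $\Lambda$ in the square. By \eqref{Q'} and the decay of $g$, the sum is bounded uniformly in $N$, $y$ and $f$. Using \eqref{Q} at $iy$, and taking the supremum over $f$, we get
$$\limsup_{N\to\infty}\frac1D\sum_{j<k}|p_j(E+iy/D)|^2\le e^{(1-2\kappa)y+o(y)}\qquad(y\to\infty).$$

Let $0<s_1<\limsup S_N(k-1)$. By Propositions \ref{jacobi} and \ref{classical}(i), the left-hand side is at least $\int_0^{s_1}Y^*R(B_s)Y\,ds$, where $Y=Y(s,iy)$. The second column of $M$ is $\psi+m_B(iy)Y$, where $m_B(iy)$ and $\|\psi\|$ stay bounded as $y\to\infty$. Since $R(B_s)$ is continuous and positive definite on $[0,s_1]$, we deduce
$$\|M(s_1,iy)\|^2\le Cy\int_{s_1-1/y}^{s_1}\|M(s,iy)\|^2\,ds\le e^{(1-2\kappa)y+o(y)}.$$
The first inequality is Gr\"onwall's. Proposition \ref{classical}(ii) gives $s_1\le1-2\kappa$, and we let $2\kappa$ increase to $1-s(t)$.
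\end{proof}

A \emph{Wigner matrix} is a Hermitian matrix $H$ such that $\sqrt NH$ has independent centered entries on and above the diagonal, with two fixed laws having finite moments of all orders. The diagonal law is real, with positive variance. An off-diagonal entry $\zeta$ satisfies $\E|\zeta|^2=1$. It is real if $\beta=1$, and it satisfies $\E\zeta^2=0$ if $\beta=2$. We allow $H$ to be multiplied by a deterministic factor $1+O(1/N)$, so that minors of size $N-1$ are again Wigner matrices.

We use two standard facts, for which see \cite{BS}. First, $\|H\|\le3$ with probability tending to one. Second, if $h$ is a vector of independent off-diagonal entries or of their conjugates, and $G$ is a deterministic matrix, then
\begin{equation}\label{quad}
\E\big|h^*Gh-\E\,h^*Gh\big|^{2p}\le C_p\,(N^{-2}\tr GG^*)^p.
\end{equation}
The only deep input is the theorem of Bourgade, Erd\H{o}s, Yau and Yin \cite{BEYY}. It states that the local correlation functions at a fixed bulk energy converge to those of the Gaussian ensemble. It implies that the points $D(\lambda_j-E)$ converge in law to $\Sine_\beta$. A factor $1+O(1/N)$ only produces a bounded shift, which is harmless since the limit is stationary.

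We also need a weak local law down to the scale $1/N$. Stronger results of this kind are in \cite{ESY,CMS}. We include a short proof, along the same lines, which covers our assumptions. Let $G(z)=(H-z)^{-1}$ and $m=N^{-1}\tr G$, and let $m_{sc}$ be the Stieltjes transform of $\rho$.

\begin{proposition}\label{local}
Let $\lambda$ range over a compact subset of $(-2,2)$. There are constants $C,C_p$ such that for $1\le y\le N$, $z=\lambda+iy/N$, and all $l$ and $p$,
$$\mathbb P\big(|m(z)-m_{sc}(z)|>Cy^{-1/4}\ \text{ or }\ |G_{ll}(z)|>C\big)\le C_p\,y^{-p}.$$
\end{proposition}
\begin{proof}
Write $1/G_{ll}=-z-m+\varepsilon_l$. Use the Schur complement formula, the bound \eqref{quad}, and the fact that removing a row and a column changes $m$ by $O(1/y)$. They give $\E[|\varepsilon_l|^{2p}(1+\Im m)^{-p}]\le C_py^{-p}$ for $1\le y\le2N$. Call $l$ exceptional at height $y$ if $|\varepsilon_l|>y^{-1/4}(1+\Im m)$. This has probability $O(y^{-p})$ for every $p$.

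We may assume that $y$ exceeds a large constant. Put $y_j=2^jy$ and $z_j=\lambda+iy_j/N$ for $0\le j\le J$, where $N\le y_J<2N$. By Markov's inequality, outside an event of probability $O(y^{-p})$, the proportion of exceptional indices at height $y_j$ is at most $y_j^{-2}$ for all $j$. We prove by descending induction that $|m(z_j)-m_{sc}(z_j)|\le Cy_j^{-1/4}$.

For a Herglotz function, the modulus and the imaginary part change by a factor at most $2$ when the height is halved. So the bound at $z_{j+1}$ gives $|m(z_j)|\le4$ and $\Im(z_j+m(z_j))\ge c$, with $c>0$ depending only on the compact set. These inequalities are obvious for $j=J$. For $l$ not exceptional at height $y_j$, it follows that
$$G_{ll}(z_j)=-(z_j+m(z_j))^{-1}+O(y_j^{-1/4})=O(1).$$
For exceptional $l$, let $j'$ be the first higher level at which $l$ is not exceptional, or $J$ if there is none. Then $|G_{ll}(z_j)|\le C2^{j'-j}$. The exceptional indices therefore contribute $O(\sum_{j'\ge j}2^{j'-j}y_{j'}^{-2})=O(y_j^{-2})$ to $m(z_j)$. Hence, at $z_j$,
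$$(m-m_{sc})(m-1/m_{sc})=m^2+z_jm+1=O(y_j^{-1/4}).$$
The imaginary part of the second factor is bounded below, and this closes the induction. The bound on $G_{ll}$ was obtained on the way.
\end{proof}

\begin{proposition}\label{minor}
Let $H$ be a Wigner matrix, let $h$ be an independent vector as in \eqref{quad}, and let $v=h/\|h\|$. Then $(\Xi_N,F_N)\to(\Xi,m_B)$ in law. Moreover, the probability that $(H,v)$ is $K$-regular tends to one when $N\to\infty$ and then $K\to\infty$.
\end{proposition}
\begin{proof}
Let $I$ be an interval of length $1/N$ in a fixed compact subset of $(-2,2)$, with center $\lambda$. Let $n(I)$ be the number of eigenvalues in $I$, and let $X_l(I)=N\sum_{\lambda_j\in I}|u_j(l)|^2$. For every $y\ge1$, these variables are bounded by $2y\Im m$ and $2y\Im G_{ll}$, evaluated at $\lambda+iy/N$. By Proposition \ref{local}, all their moments are bounded. In the same way $\Im m(\lambda+iy/N)$ has bounded moments, so
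\begin{equation}\label{L1}
\E\,|\Im m-\Im m_{sc}|(\lambda+iy/N)\le Cy^{-1/4}\qquad(1\le y\le N).
\end{equation}
By a union bound, outside an event of probability $O(N^{-10})$, all eigenvectors with eigenvalue in the compact set satisfy $\|u_j\|_\infty\le N^{-1/4}$.

Conditionally on $H$, the Lindeberg theorem then shows that any bounded number of the variables $\sqrt N\langle h,u_j\rangle$ are asymptotically independent standard Gaussians, real or complex. Since $\|h\|\to1$, the theorem of \cite{BEYY} gives $\Xi_N\to\Xi$. The second assumption of Proposition \ref{criterion} follows from \eqref{quad} and Proposition \ref{local}. This proves the first statement.

By the Berry--Esseen theorem, applied to the real or the imaginary part of $\langle h,u_j\rangle$,
\begin{equation}\label{weights}
\E\,\#\{j:\ \lambda_j\in I,\ N|\langle h,u_j\rangle|^2<\varepsilon\}\le C(\varepsilon^{1/2}+N^{-1/4}).
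\end{equation}
Next, for $\varepsilon\le1$, let $\mathcal G$ be the set of $j$ such that $\lambda_j\in I$ and another eigenvalue lies within $\varepsilon/N$ of $\lambda_j$. Fix $l$. Let $H'$ be the minor obtained by removing row and column $l$, and let $h'$ be the removed column without its diagonal entry. For $j\in\mathcal G$, interlacing provides an eigenpair $(\lambda',u')$ of $H'$ with $|\lambda'-\lambda_j|\le\varepsilon/N$. The eigenvalue equation for $u_j$ gives $|u_j(l)|\,|\langle h',u'\rangle|\le\varepsilon/N$. So $N|u_j(l)|^2\le\varepsilon$, unless $N|\langle h',u'\rangle|^2<\varepsilon$. Let $\Omega_l$ be the event that the latter inequality holds for some eigenvalue of $H'$ within $1/N$ of $I$. Then
$$N\sum_{j\in\mathcal G}|u_j(l)|^2\le\varepsilon\,n(I)+X_l(I)\mathbf 1_{\Omega_l}.$$
We average over $l$, and use the Cauchy--Schwarz inequality and \eqref{weights} for $(H',h')$. This gives
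\begin{equation}\label{gaps}
\E\,\#\mathcal G\le C(\varepsilon^{1/4}+N^{-1/8}).
\end{equation}

Let $\Lambda$ consist of the points $x=D(\lambda_j-E)$, $\lambda_j\in I_0$, for which both $N|\langle h,u_j\rangle|^2$ and the distance to the other rescaled eigenvalues are at least $(1+|x|)^{-1}$. By \eqref{weights} and \eqref{gaps}, the expected number of discarded points in $[-X,X]$ is $O(X^{7/8})$ for $X\ge1$. Summing over dyadic $X$, we see that the supremum over $X$ of this number divided by $(1+X)^\theta$ is tight.

It remains to bound the discrepancy $\Delta_0(x)$, between $0$ and $x$, of the set of all rescaled eigenvalues. Let $2\le|x|\le\delta_0D$. Convolve the indicator function of the interval between $0$ and $x$ with the Poisson kernel at height $y=|x|^{4/5}$. Since $\E\,n(I)\le C$, this changes the count by $O(y\log|x|)$ in $L^1$; the eigenvalues at distance of order one from $I_0$ contribute $O(y)$. By \eqref{L1}, the smoothed count differs from the semicircle prediction by $O(|x|y^{-1/4}+y)$ in $L^1$. Hence $\E|\Delta_0(x)|\le C|x|^{4/5}\log|x|$. The sum of $\E|\Delta_0(x)|/|x|^\theta$ over the points $x=\pm j^{20}$, $j\ge2$, in our range, and over its two endpoints, is therefore bounded. Consecutive points of this grid are at distance $O(|x|^\theta)$. By the monotonicity of counting functions, $\sup_x|\Delta_0(x)|/(1+|x|)^\theta$ is tight.
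\end{proof}

We can now prove the main result on Wigner matrices.

\begin{theorem}\label{wigner}
Let $H_N$ be Wigner matrices, with $\beta=1$ or $2$. Let $v=e_1$, and fix $E\in(-2,2)$. The matrices can be coupled with a path $B$ started from $w$ so that the following holds almost surely. The sequence is convergent, $\Xi_N\to\Xi$, and for every $t<t_*$, with $s(t)=1-\sqrt{1-t/t_*}$,
\begin{equation}\label{ham}
A_N(\lfloor tN\rfloor)\longrightarrow\int_0^{s(t)}R(B_s)\,ds.
\end{equation}
Moreover, the continued fractions \eqref{cf} satisfy
\begin{equation}\label{path}
\frac1N\sum_{k\le tN}\min\big(1,\,d(Z_k,B_{s(k/N)})\big)\longrightarrow0.
\end{equation}
\end{theorem}
\begin{proof}
It suffices to find a coupling in which these convergences hold in probability. They then hold jointly in law, and Skorokhod's theorem applies. We freely pass to subsequences along which a convergence in probability is almost sure.

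\emph{The clock of the minor.} Consider first a pair $(H,v)$ as in Proposition \ref{minor}, and couple it with $B$ so that $(\Xi_N,F_N)\to(\Xi,m_B)$. Proposition \ref{minor} holds at every bulk energy. So the assumptions of Theorem \ref{general} are satisfied, and its conclusion (a) holds, with \eqref{semi}.

Let $t<t_*$ and $k=\lfloor tN\rfloor$. If $S<1$ is a limit point of $S_N(k)$, Proposition \ref{two}(ii) gives $\varphi_t(E+i\eta)\le S\eta\Im w$. Letting $\eta\to0$, we get $S\ge s(t)$. Conversely, suppose that $S_N(k-1)\ge s(t)+\varepsilon$ with probability bounded below along a subsequence. For $K$ large, the same is true of the intersection of this event with $K$-regularity. With positive probability this intersection then occurs infinitely often, which contradicts Proposition \ref{upper}. Since $s$ is continuous and $S_N$ is monotone, $S_N(\lfloor tN\rfloor)\to s(t)$ in probability. By \eqref{soft}, we obtain \eqref{ham} for this pair.

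\emph{Return to the first basis vector.} Let $H'$ be the minor of $H_N$ obtained by removing the first row and column, and let $h$ be the first column without its first entry. The Jacobi matrix of $(H',h/\|h\|)$ is that of $(H_N,e_1)$ with its first row and column removed. We have $a_1\to0$ and $b_1=\|h\|\to1$. Mark with a prime the quantities attached to the minor. Then $\xi_{k+1}=T_1(E)^T\xi'_k$ and
$$F_N(z)=\big(a_1-E-z/D-b_1^2F'_{N-1}(zD'/D)\big)^{-1},\qquad D'/D\to1.$$
Let $B'$ be the path obtained for the minor, and put $B=-1/(E+B')$. The map $Z\mapsto-1/(E+Z)$ is an isometry fixing $w$, so $B$ has the same law as $B'$. By \eqref{cov}, we get $F_N\to m_B$ and \eqref{ham} for $(H_N,e_1)$. The function $m_B=-1/(E+m_{B'})$ has exactly one pole between consecutive poles of $m_{B'}$, and the eigenvalues of $H_N$ interlace with those of $H'$. So the rescaled eigenvalues of $H_N$ converge one by one to the poles of $m_B$, with their weights. This means that $\Xi_N\to\Xi$.

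\emph{The Lanczos coefficients.} Put $r_j=1-j/N$. Theorem \ref{general}(a) for the minor gives the limits of the leading coefficient of $p_k$ and of the second moment of its zeros. By \eqref{semi}, they read
$$\frac1N\sum_{j\le tN}\log b_j^2\to\int_0^t\log(1-u)\,du,\qquad\frac1N\sum_{j\le tN}(a_j^2+2b_j^2)\to\int_0^t2(1-u)\,du.$$
As $b_j$ is bounded above, the first convergence is locally uniform in $t<1$, and we may sum by parts against $r_j$. We obtain a sum rule of the type of \cite{KS}:
$$\frac1N\sum_{j\le tN}\Big[a_j^2+2r_j\Big(\frac{b_j^2}{r_j}-1-\log\frac{b_j^2}{r_j}\Big)\Big]\longrightarrow0.$$
All the terms are nonnegative. Hence, for every $\eta>0$, the inequality $|a_j|+|b_j^2-r_j|\le\eta$ holds for all but $o(N)$ of the indices $j\le tN$.

\emph{The path.} Definition \eqref{cf} says that $T_k(E)$ maps $(-Z_k,1)^T$ to a multiple of $(-\omega_k,1)^T$. By \eqref{cov}, for $c\in\R^2$ and the solution $u_j=\xi_j\cdot c$ of \eqref{rec},
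$$c^TR(Z_k)c=\frac{|u_{k+1}+\omega_kb_ku_k|^2}{2\Im\omega_k}.$$
Suppose for a moment that the coefficients are constant, with $a_j=0$ and $b_j^2=r=1-t>E^2/4$. Write $E=2\sqrt r\cos\phi$ with $0<\phi<\pi$. Then $u_j=\varkappa\cos(j\phi+\phi_0)$ for some $\varkappa,\phi_0$, and $\omega=-e^{-i\phi}/\sqrt r$. The quadratic form above is equal to $\frac12\varkappa^2\sqrt r\sin\phi$, while the average of $u_j^2$ over $L$ consecutive indices is $\frac12\varkappa^2(1+O(1/L))$. Note also that $s'(t)=N/(D\sqrt r\sin\phi)$.

Now fix $t<t_*$ and $\varepsilon>0$, and cut $[1,tN]$ into blocks of a large fixed length $L$. By the preceding computation and by continuity, there is $\eta>0$ with the following property. On any block where $|a_j|+|b_j^2-r_j|\le\eta$ throughout, and for $N$ large,
$$\frac1N\sum_{k}s'(k/N)\,R(Z_k)\le\frac{1+\varepsilon}D\sum_k\xi_k\xi_k^T$$
as quadratic forms. Call such blocks good. They contain all but $o(N)$ indices. Divide $[0,t]$ into short intervals $[t_i,t_{i+1}]$. Sum the inequality over the good blocks contained in $[t_iN,t_{i+1}N]$, multiply by $R(B_{s(t_i)})^{-1}$, and take the trace. By \eqref{cov} and \eqref{ham},
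$$\limsup_N\frac1N\sum_{k\text{ good}}s'(k/N)\cosh d(Z_k,B_{s(t_i)})\le(1+\varepsilon)\int_{s(t_i)}^{s(t_{i+1})}\cosh d(B_s,B_{s(t_i)})\,ds.$$
Without the factor $\cosh d$, the left-hand side would be $s(t_{i+1})-s(t_i)$. Subtract this quantity and sum over $i$. By the continuity of $B$, the resulting bound tends to zero with $\varepsilon$ and the mesh of the division. Since $s'$ is bounded below, this proves \eqref{path}.
\end{proof}

\section{A flow of operators on the limit space}\label{s5}

We finally translate the preceding results into a convergence of operators. Consider a convergent sequence such that $\Xi_N\to\Xi$. Suppose that $A_N(\lfloor tN\rfloor)\to A(s(t))$ for a dense set of $t$ with $s(t)<1$, where $s$ is a continuous nondecreasing function from $[0,1]$ onto itself. By monotonicity, the convergence is uniform on compact subsets of $\{s<1\}$.

A function $g:[0,1)\to\C^2$, continuous with compact support and extended by $g(1)=0$, defines a slowly modulated wave in the Lanczos basis:
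$$\iota_Ng=D^{-1/2}\sum_k\big(\xi_k\cdot g(s(k/N))\big)\,v_k\in\C^N.$$
Our assumption gives $\langle\iota_Ng,\iota_Ng'\rangle\to\langle g,g'\rangle_{\mathcal H}$.

\begin{definition}
Vectors $u_N\in\C^N$ \emph{converge to} $f\in\mathcal H$ if $\|u_N\|\to\|f\|$ and $\langle u_N,\iota_Ng\rangle\to\langle f,g\rangle$ for all such $g$.
\end{definition}

Equivalently, $\|u_N-\iota_Ng\|\to\|f-g\|$ for all $g$. Since these functions are dense in $\mathcal H$, limits are unique and are compatible with linear combinations and inner products. Put
$$\mathcal T_N=D(H_N-E_N),\qquad U_N=e^{i(H_N-E_N)},\qquad T^\alpha=e^{i\alpha\mathcal T}\quad(\alpha\in\R).$$

\begin{proposition}\label{flow}
Under the assumptions above, the following holds.
\begin{enumerate}
\item[(i)] For each $j$, the unit eigenvector of $\mathcal T_N$ whose eigenvalue tends to $x_j$, normalized by a positive inner product with $v$, converges to $f_j=Y(\cdot,x_j)/\|Y(\cdot,x_j)\|$.
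\item[(ii)] If $u_N$ converges to $f$ and $\alpha_N/D\to\alpha$, then $U_N^{\alpha_N}u_N$ converges to $T^\alpha f$, where $U_N^{\alpha_N}=e^{i\alpha_N(H_N-E_N)}$.
\item[(iii)] There are contractions $W_N:\mathcal H\to\C^N$ such that $W_Nf$ converges to $f$ for all $f$. For any such family and any $z\notin\R$, in operator norm,
$$\big\|(\mathcal T_N-z)^{-1}-W_N(\mathcal T-z)^{-1}W_N^*\big\|\longrightarrow0.$$
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $x_j^N$ be the eigenvalue, $u_j^N$ the eigenvector, and $q_j=|\langle v,u_j^N\rangle|^2$. For large $N$ the eigenvalue is simple and $q_j>0$. By Proposition \ref{jacobi}, the coordinate of $u_j^N$ along $v_k$ is $\sqrt{q_j}\;\xi_k\cdot Y_N(k,x_j^N)$. Since $\Xi_N\to\Xi$, we have $Dq_j\to\|Y(\cdot,x_j)\|^{-2}$. By \eqref{soft}, $Y_N(k,x_j^N)-Y(s(k/N),x_j)\to0$, uniformly when $s(k/N)$ stays away from $1$. Hence $\langle u_j^N,\iota_Ng\rangle\to\langle f_j,g\rangle$, and both norms are equal to one.

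(ii) By (i), $\langle u_N,u_j^N\rangle\to\langle f,f_j\rangle$. The $f_j$ form an orthonormal basis of $\mathcal H$, and $\|u_N\|\to\|f\|$. So, up to an arbitrarily small error in norm, $u_N$ is a combination of a fixed finite number of the $u_j^N$. On $u_j^N$, the operator $U_N^{\alpha_N}$ is the multiplication by $e^{i\alpha_Nx_j^N/D}$, which tends to $e^{i\alpha x_j}$.

(iii) For the existence, send $f_j$ to $u_j^N$ for a slowly growing finite set of indices, and to $0$ for the others. For any family as in the statement, $\|W_Nf_j-u_j^N\|\to0$. Restrict both resolvents to the eigenvalues in $[-X,X]$, where $\pm X$ are not eigenvalues of $\mathcal T$. This creates errors $O(1/X)$ in norm. Since $\Xi_N\to\Xi$, the two finite sums which remain correspond term by term, and their difference tends to zero.
\end{proof}

\begin{corollary}\label{final}
For Wigner matrices, at every fixed $E\in(-2,2)$, the three conclusions of Proposition \ref{flow} hold almost surely in the coupling of Theorem \ref{wigner}, with $s(t)=1-\sqrt{(1-t/t_*)_+}$. They also hold in the coupling of Theorem \ref{general}, almost surely on the event that $t\mapsto s_E(t)$ extends continuously from the rationals to a function from $[0,1]$ onto itself.
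\end{corollary}
\begin{proof}
These theorems provide the assumptions of Proposition \ref{flow}.
\end{proof}

In particular, let $u_N$ converge to $f$, let $\alpha_N/D\to\alpha$, and let $s(t)<1$. Approximating $T^\alpha f$ by continuous functions, we get
$$\sum_{k\le tN}|\langle v_k,U_N^{\alpha_N}u_N\rangle|^2\longrightarrow\int_0^{s(t)}(T^\alpha f)^*R(B_s)\,T^\alpha f\,ds.$$
Thus, over times of order $N$, a wave packet spreads along the Lanczos basis of any Wigner matrix according to the flow of the $\Sine_\beta$ operator.

\end{document}
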